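\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\im}{\mathbf{i}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathbf e}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Limit shape and fluctuations of Macdonald plane partitions\\ with fixed $q$ and $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit shape and the global fluctuations of large random plane partitions with Macdonald weights, for all fixed $q,t\in(-1,1)$. The shape is given by an obstacle problem on the circle. The fluctuations form a Gaussian Free Field whose coupling constant varies over the surface unless $q=t$. We obtain the same results for Macdonald measures with two equal specializations, including the $(q,t)$--Plancherel measure. Our main tools are the Macdonald-type difference operators with power sum eigenvalues, which we let act on the partition rather than on the variables.
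\end{abstract}

\tableofcontents

\section{Introduction}

A basic model of a random surface is a pile $\pi$ of unit cubes in the corner of a room, or \emph{plane partition}, sampled with probability proportional to $e^{-|\pi|/L}$. Here $|\pi|$ is the number of cubes and $L\to\infty$. One describes the pile by its height in the direction $(1,1,1)$. The height divided by $L$ converges to a deterministic limit shape \cite{CK}, \cite{OR}, and the centered height converges to a pullback of the Gaussian Free Field, see \cite{Ahn}. The counterparts of this Law of Large Numbers and Central Limit Theorem for the Plancherel measure on ordinary partitions are the theorems of Vershik--Kerov \cite{VK} and Logan--Shepp \cite{LS}, and of Kerov \cite{IO}.

Both models are built from Schur functions, and both have a deformation built from Macdonald functions with parameters $q,t$. For plane partitions it was introduced by Vuleti\'c \cite{V2}, and it is one of the first examples of the Macdonald processes of \cite{BC}. Its global behavior has been studied in two situations. The first is that of free fermions: $q=t$, and the boundary case $q=0$, $t=-1$ of \cite{V1}. The second is the regime in which $q,t\to1$ as the system grows. There Ahn \cite{Ahn} recovered the Schur limit shape and the Gaussian Free Field, up to rescaling. The dynamical loop equations of \cite{GH}, \cite{HXX} are applied in the same regime, and the results \cite{DF}, \cite{Moll} on Jack measures concern its endpoint.

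Much less is known when $q\ne t$ stay fixed. For $q=0$, Dimitrov \cite{Dim} found the shape and the Tracy--Widom fluctuations of the boundary of the bottom layer of the pile. As far as we know, the limit shape of the pile itself has not been determined for any $q\neq t$ in $(-1,1)$, and neither have its fluctuations. The same applies to the $(q,t)$--Plancherel measure. These are the questions we answer.

\bigskip

Let $\W$ be the operator on the circle which fixes constants and multiplies $e^{\pm\im n\phi}$ by $\frac{1-t^n}{1-q^n}$. With each diagonal slice of the pile we associate an explicit function $f$ on the circle. The limiting height at position $v$ of the slice is read from the mean of the unique function $\eps$ satisfying
\begin{equation}\label{eq:intro}
\eps\ge0,\qquad \W\eps\ge f-v,\qquad \W\eps=f-v\ \text{ on }\{\eps>0\},
\end{equation}
see Theorems \ref{thm:lln} and \ref{thm:lln2}. The fluctuations are Gaussian, and their covariance is expressed through $\partial_v\eps$, see Theorems \ref{thm:clt} and \ref{thm:clt2}.

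The covariance is best understood in suitable coordinates $(s,\alpha)$ on a strip. By Theorem \ref{thm:gff} it becomes a multiple of the Green function of $-\operatorname{div}(Z(\alpha)^{-2}\nabla)$, where $Z$ comes from a linear integral equation and is constant only if $q=t$. Such \emph{inhomogeneous} free fields were predicted for trapped Bose gases by Brun and Dubail \cite{BD}, and for interacting surfaces with a curved limit shape by Granet, Budzik, Dubail, and Jacobsen \cite{GBDJ}, who tested the prediction numerically on the six-vertex model. The proofs of free field fluctuations for interacting dimers \cite{GMT} and for the six-vertex model \cite{DKLM} concern flat surfaces, where the coupling is constant. For the five-vertex model, curved limit shapes were computed in \cite{dGKW}.

Our operators are related to those of Gorin and Zhang \cite{GZ}, who replace the usual Macdonald operators by the operators of Negut \cite{Negut}, whose eigenvalues are the power sums $\sum_i(q^{\lambda_i}t^{1-i})^n$. In \cite{GZ} the $n$th operator is an $n$--fold integral that collapses in the limit to a single integral, and only connected terms survive in cumulants. For fixed $q,t$ these eigenvalues are dominated by one end of the diagram, so we use the operators differently. By the symmetry between the index and the variables of Macdonald polynomials, they also act on functions of $\lambda$, and there they move $n$ boxes at a time. A similar collapse occurs in this form: only connected clusters of boxes contribute, and each operator is a single sum of local terms along the boundary of $\lambda$. We prove this from the Pieri rule, without contour integrals. The local terms satisfy two positivity constraints, one for rows and one for columns. Together with the known size of $\lambda$, these force \eqref{eq:intro}. The commutator of a linear statistic with one of the operators is again a sum of local terms, and its convergence to a constant gives Gaussianity.

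\bigskip

Several other ingredients have precedents. Jack measures were treated as coherent states by Moll \cite{Moll}, and Schur measures as ground states of fermions in a linear potential in \cite{BBW}. Equation \eqref{eq:intro} has the form of the dressed energy equation of the Bethe ansatz, which goes back to \cite{LL}. For $q=0$ its kernel is that of the $q$--boson model \cite{BIK}, whose relation to Hall--Littlewood functions is explained in \cite{Ts}. We do not use the Bethe ansatz. The double commutator bound in Section \ref{sec:clt} is a version of the sum rule used by Feynman \cite{Fe}, and the identities in the appendix belong to Krein's theory \cite{Kr}.

\section{Background and setup}

\subsection{Macdonald measures and plane partitions}

Throughout the text $q,t\in(-1,1)$ are fixed, and
\[
w_n=w_{-n}=\frac{1-t^n}{1-q^n}\quad(n\ge1),\qquad w_0=1 .
\]
Let $\Lambda=\mathbb C[p_1,p_2,\dots]$ be the algebra of symmetric functions. In the Macdonald scalar product the monomials $\prod_n p_n^{m_n}$ are orthogonal, with squared norms $\prod_n m_n!\,(n/w_n)^{m_n}$. The Macdonald functions $P_\lambda$ form an orthogonal basis, and $Q_\lambda=b_\lambda P_\lambda$ with $b_\lambda=\|P_\lambda\|^{-2}$. We refer to \cite[Chapter VI]{Mac} for these functions and for the skew functions $P_{\lambda/\mu}$. The formulas that we quote are analytic in $|q|,|t|<1$, so they hold in our range of parameters. The number $P_{\lambda/\mu}(1)$ vanishes unless $\lambda/\mu$ is a horizontal strip. In that case it is a ratio of products of factors $1-q^it^j$ with $i,j\ge0$, $i+j>0$, and hence is positive.

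For a real sequence $a=(a_n)_{n\geq1}$ and $F\in\Lambda$, we write $F[a]$ for the value of $F$ at $p_n=a_n$. All such sequences below decay exponentially in $n$.

\begin{defn}
The \emph{symmetric Macdonald measure} is the probability measure on partitions
\[
\mathbb M_a(\lambda)=b_\lambda P_\lambda[a]^2\exp\Big(-\sum_{n\ge1}\frac{w_na_n^2}{n}\Big).
\]
If $a_n=0$ for $n\ge2$, it is the (Poissonized) \emph{$(q,t)$--Plancherel measure}.
\end{defn}

A plane partition $\pi=(\pi_{ij})_{i,j\geq1}$ is encoded by its diagonal slices $\lambda^k=(\pi_{i,i+k})_{i\geq 1}$ and $\lambda^{-k}=(\pi_{i+k,i})_{i\geq 1}$, $k\ge0$. Adjacent slices interlace.

\begin{defn}[\cite{V2}]
The \emph{Macdonald plane partition} with parameter $r\in(0,1)$ has distribution proportional to
\begin{equation}\label{eq:pp}
r^{|\pi|}\,b_{\lambda^0}\prod_{k\ge0}P_{\lambda^k/\lambda^{k+1}}(1)\,P_{\lambda^{-k}/\lambda^{-k-1}}(1).
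\end{equation}
For $q=t$ this weight is $r^{|\pi|}$.
\end{defn}

The product form of \eqref{eq:pp} shows that $(\lambda^k)_{k\in\Z}$ is a Markov chain, invariant under $k\mapsto-k$. The factor $r^{|\pi|}$ can be absorbed by evaluating the $k$th pair of skew functions at $r^{k+1/2}$. Let $z^k_n=r^{n(k+1/2)}/(1-r^n)$ be the power sums of $r^{k+1/2},r^{k+3/2},\dots$. The branching rule gives
\begin{equation}\label{eq:trans}
\mathrm{Prob}(\lambda^{k+1}=\mu\mid\lambda^k=\lambda)=P_{\lambda/\mu}(r^{k+1/2})\frac{P_\mu[z^{k+1}]}{P_\lambda[z^k]},\qquad k\ge0 .
\end{equation}
By the skew Cauchy identity, the law of $\lambda^k$ is proportional to $P_\lambda[z^{|k|}]Q_\lambda[z^0]$. Since $P_\lambda$ is homogeneous, this means that
\begin{equation}\label{eq:slice}
\lambda^k\ \text{ has law }\ \mathbb M_{a^k},\qquad a^k_n=\frac{r^{n(|k|+1)/2}}{1-r^n}.
\end{equation}

The \emph{content} of the box in row $i$ and column $j$ is $j-i$. The \emph{height function} $h_\lambda(x)$, $x\in\Z$, is the number of boxes of $\lambda$ with content $x$. Equivalently,
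\begin{equation}\label{eq:height}
h_\lambda(x)=\#\{i\ge1:\lambda_i-i\ge x\}-\max(-x,0).
\end{equation}
For a plane partition, $h_{\lambda^k}(x)$ counts the cubes on a line parallel to $(1,1,1)$. It is $1$--Lipschitz in each of $k$ and $x$. We call the integers $\lambda_i-i$ \emph{particles}. The remaining integers are \emph{holes}; they are the numbers $j-1-\lambda'_j$, where $\lambda'$ is the transposed partition.

\subsection{An obstacle problem on the circle}

Let $\mathbb T=\R/2\pi\Z$, and write $(F,G)=\int_{\mathbb T}FG\,\frac{d\phi}{2\pi}$. Define $\W$ on $L^2(\mathbb T)$ by $\W e^{\im n\phi}=w_ne^{\im n\phi}$. It is positive definite, bounded, and has a bounded inverse. Moreover,
\[
\W F(\phi)=F(\phi)+K*F(\phi)=F(\phi)+\int_{\mathbb T}K(\phi-\phi')F(\phi')\frac{d\phi'}{2\pi},\qquad K(\phi)=\sum_{n\neq0}(w_n-1)e^{\im n\phi}.
\]
The kernel $K$ is even, real-analytic, and has mean zero.

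\begin{defn}\label{def:obs}
For a real $f\in L^2(\mathbb T)$ with mean zero and $v\in\R$, let $\eps_v$ be the maximizer in
\[
\mathcal E(v)=\max_{\eps\ge0}\Big\{(f-v,\eps)-\tfrac12(\eps,\W\eps)\Big\}.
\]
We set
\[
\eta_v=\W\eps_v-f+v,\qquad \mathfrak h(v)=(1,\eps_v)-\max(-v,0),\qquad \rho_v=-\partial_v\eps_v,\qquad \hat\rho_v(n)=(e^{\im n\phi},\rho_v).
\]
\end{defn}

Thus $\eps_v$ is the projection of $\W^{-1}(f-v)$ onto the cone of nonnegative functions, in the scalar product $(\cdot,\W\cdot)$. It is therefore unique and Lipschitz in $(f,v)$, and $\rho_v\in L^2(\mathbb T)$ exists for almost every $v$. The projection is characterized by
\begin{equation}\label{eq:kkt}
\eps_v\ge0,\qquad\eta_v\ge0,\qquad\eps_v\eta_v=0,
\end{equation}
which is \eqref{eq:intro}. For continuous $f$ put $v_+=\max f$ and $v_-=\min\W^{-1}f$. By \eqref{eq:kkt}, $\eps_v=0$ exactly when $v\ge v_+$, and $\eta_v=0$ exactly when $v\le v_-$. In particular, $\mathfrak h$ vanishes outside $(v_-,v_+)$.

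\begin{lemma}\label{lem:obs}
Let $f$ be continuous. Then $\int_\R\mathfrak h(v)\,dv=\frac12(f,\W^{-1}f)$. For almost every $v$, the sets $\{\eps_v>0\}$ and $\{\eta_v>0\}$ partition $\mathbb T$ up to a null set, $\W\rho_v=1$ on the first one, and $\rho_v=0$ on the second one.
\end{lemma}

\begin{proof}
We have $\mathcal E'(v)=-(1,\eps_v)$. Also $\mathcal E(v)=0$ for $v\ge v_+$, and $\mathcal E(v)=\frac12(f,\W^{-1}f)+\frac12v^2$ for $v\le v_-$. This gives the integral.

Suppose that $\rho_v$ exists. On $\{\eps_v=0\}$ the left and right difference quotients of $\eps_v$ in $v$ have opposite signs, so $\rho_v=0$ there. In the same way $\partial_v\eta_v=1-\W\rho_v$ vanishes on $\{\eta_v=0\}$. On the intersection of these two sets we get $1-K*\rho_v=0$. This function is real-analytic with mean $1$, so the intersection is a null set. The claims now follow from \eqref{eq:kkt}.
\end{proof}

\subsection{The inhomogeneous Gaussian Free Field}

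For $\alpha\in[0,\pi]$, let $\rho^\alpha$ be the function supported on $[-\alpha,\alpha]$ with $\W\rho^\alpha=1$ on that arc. It exists and is unique since $\W$ is positive definite. Let
\[
Z(\alpha)=1-K*\rho^\alpha(\alpha)
\]
be its value at the endpoint. By Proposition \ref{prop:krein}, $Z$ is smooth and positive on $[0,\pi]$, and it is constant only if $q=t$.

\begin{defn}
Let $G$ be the Green function of $-\operatorname{div}(Z(\alpha)^{-2}\nabla)$ in the strip $\{(s,\alpha):s\in\R,\ 0<\alpha<\pi\}$, with Dirichlet boundary conditions. The \emph{inhomogeneous Gaussian Free Field} $\mathcal G$ is the centered generalized Gaussian field with covariance $\pi^{-1}G$.
\end{defn}

The field has no values at points, but it can be paired with bounded densities on the sections $s=\mathrm{const}$. Near the diagonal its covariance behaves as $-\frac{Z(\alpha)^2}{2\pi^2}\log(\text{distance})$.

\section{Main results}

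For symmetric Macdonald measures, we let $a$ depend on $L\to\infty$ so that
\begin{equation}\label{eq:regime}
\lim_{L\to\infty}\frac{a_n}{L}=c_n,\qquad |a_n|\le CLe^{-n/C},\qquad n\geq 1,
\end{equation}
with $C$ independent of $n$ and $L$. We use Definition \ref{def:obs} with
\begin{equation}\label{eq:f}
f(\phi)=2\sum_{n\ge1}w_nc_n\cos n\phi .
\end{equation}
Since $f$ is even, the numbers $\hat\rho_v(n)$ are real.

For plane partitions we take $r=e^{-1/L}$. By \eqref{eq:slice}, the slice $k=\lfloor\tau L\rfloor$ with $\tau\ne0$ satisfies \eqref{eq:regime} with $c_n=e^{-n|\tau|/2}/n$. The corresponding function is
\begin{equation}\label{eq:ftau}
f_\tau(\phi)=2\sum_{j\ge0}\log\left|\frac{1-tq^je^{-|\tau|/2+\im\phi}}{1-q^je^{-|\tau|/2+\im\phi}}\right| .
\end{equation}
It belongs to $L^2(\mathbb T)$ for $\tau=0$ as well. We add the index $\tau$ to the objects built from $f_\tau$.

We begin with the Law of Large Numbers.

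\begin{theorem}\label{thm:lln}
Let $\lambda$ have law $\mathbb M_a$. In the regime \eqref{eq:regime},
\[
\lim_{L\to\infty}\ \sup_{v\in\R}\big|L^{-1}h_\lambda(\lfloor vL\rfloor)-\mathfrak h(v)\big|=0\quad\text{in probability.}
\]
\end{theorem}

\begin{theorem}\label{thm:lln2}
For the Macdonald plane partition with $r=e^{-1/L}$, the function $L^{-1}h_{\lambda^{\lfloor\tau L\rfloor}}(\lfloor vL\rfloor)$ converges to $\mathfrak h_\tau(v)$ in probability, uniformly for $(\tau,v)$ in compact subsets of $\R^2$.
\end{theorem}

\begin{rem}
For $q=t$ we have $\eps_v=\max(f-v,0)$, which gives the shapes of \cite{VK}, \cite{LS}, and \cite{CK}. For $q=0$ the equation on $\{\eps_v>0\}$ reads
\[
\eps_v(\phi)-\int_{\mathbb T}\frac{(1-t^2)\,\eps_v(\phi')}{1-2t\cos(\phi-\phi')+t^2}\frac{d\phi'}{2\pi}=f(\phi)-v-(1,\eps_v).
\]
For all $q,t$ we have $v_-(\tau)=-2\log(1+e^{-|\tau|/2})$. Thus the base of the limiting pile does not depend on the parameters, in agreement with \cite{Dim}.
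\end{rem}

Next come the Central Limit Theorems. For real $g\in C_c^\infty(\R)$ consider the linear statistic
\[
X_g(\lambda)=\frac1L\sum_{x\in\Z}g(x/L)\,h_\lambda(x),\qquad\text{and set}\qquad m_n(g)=\int_\R g(v)\hat\rho_v(n)\,dv .
\]
This is a Riemann sum of the unscaled height function.

\begin{theorem}\label{thm:clt}
Let $\lambda$ have law $\mathbb M_a$. In the regime \eqref{eq:regime}, $X_g(\lambda)-\E X_g(\lambda)$ converges in distribution to a centered Gaussian variable with variance
\[
\sum_{n\ge1}n\,w_n\,m_n(g)^2 .
\]
\end{theorem}

\begin{theorem}\label{thm:clt2}
Take nonzero reals $\tau_1,\dots,\tau_d$ and real $g_1,\dots,g_d\in C_c^\infty(\R)$. For the Macdonald plane partition with $r=e^{-1/L}$, the vector
\begin{equation}\label{eq:vec}
\Big(X_{g_i}(\lambda^{\lfloor\tau_iL\rfloor})-\E X_{g_i}(\lambda^{\lfloor\tau_iL\rfloor})\Big)_{i=1}^d
\end{equation}
converges in distribution to a centered Gaussian vector with covariance matrix
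\begin{equation}\label{eq:cov}
\sum_{n\ge1}n\,w_n\,m_{\tau_i,n}(g_i)\,m_{\tau_j,n}(g_j)\,e^{-n|\tau_i-\tau_j|/2}.
\end{equation}
\end{theorem}

The last theorem identifies this limit with a pullback of $\mathcal G$.

\begin{theorem}\label{thm:gff}
For $\tau\ne0$ and $v_-(\tau)<v<v_+(\tau)$, the set $\{\eps_{\tau,v}>0\}$ is an arc $|\phi|<\alpha(\tau,v)$. The map $v\mapsto\alpha(\tau,v)$ is a decreasing diffeomorphism onto $(0,\pi)$. The vector \eqref{eq:vec} converges in distribution to
\[
\left(\int_{v_-(\tau_i)}^{v_+(\tau_i)}g_i(v)\,\mathcal G\big(\tau_i/2,\alpha(\tau_i,v)\big)\,dv\right)_{i=1}^d .
\]
The same statements hold for the $(q,t)$--Plancherel measure with $c_1>0$, with a single section of $\mathcal G$.
\end{theorem}

\begin{rem}
The fluctuation theorems exclude the central slice $\tau=0$, where \eqref{eq:regime} fails. We also do not treat Macdonald measures whose two specializations cannot be made equal by rescaling.
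\end{rem}

\subsection*{Organization of the proofs}
Section \ref{sec:op} proves the locality and positivity of the difference operators. Section \ref{sec:lln} finds the limits of their local terms and deduces Theorems \ref{thm:lln} and \ref{thm:lln2}. Theorems \ref{thm:clt} and \ref{thm:clt2} are proved in Section \ref{sec:clt}, and Theorem \ref{thm:gff} in Section \ref{sec:gff}. The appendix collects identities for integral equations on an arc. Constants $C$ never depend on $L$.

\section{Difference operators}\label{sec:op}

The goal of this section is Proposition \ref{prop:pos}. We realize $\mathbb M_a$ as a vector in a Fock space in Section \ref{ssec:fock}, prove that the operators are local in Section \ref{ssec:loc}, and derive the positivity constraints in Section \ref{ssec:pos}.

\subsection{Fock space and coherent states}\label{ssec:fock}

Let $\mathcal F$ be the Hilbert space completion of $\Lambda$, with the orthonormal basis $|\lambda\rangle=P_\lambda/\|P_\lambda\|$. Functions of $\lambda$ act on $\mathcal F$ as diagonal operators. We write $p_n$ for multiplication by $p_n$, and $D$ for the diagonal operator $|\lambda|$. Then
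\[
p_n^*=\frac{n}{w_n}\frac{\partial}{\partial p_n},\qquad D=\sum_{n\ge1}w_np_np_n^* .
\]
By the Cauchy identity,
\[
\ev(a):=\exp\Big(\sum_{n\geq1}\frac{w_na_np_n}{n}\Big)=\sum_\lambda b_\lambda^{1/2}P_\lambda[a]\,|\lambda\rangle .
\]
These vectors span a dense subspace of $\mathcal F$, and $\langle\ev(a),\ev(\delta)\rangle=e^{a\cdot\delta}$ with $a\cdot\delta=\sum_nw_na_n\delta_n/n$. Hence
\[
U_a\ev(\delta)=e^{-a\cdot a/2-a\cdot\delta}\,\ev(a+\delta)
\]
defines a unitary operator, the usual Weyl operator. The unit vector $\Omega_a=U_a1$ satisfies $\mathbb M_a(\lambda)=\langle\lambda|\Omega_a\rangle^2$. We also have $U_a^{-1}p_n^*U_a=p_n^*+a_n$ and $U_a^{-1}p_nU_a=p_n+a_n$, so that
\begin{equation}\label{eq:H}
U_a^{\mp1}DU_a^{\pm1}=D\pm\sum_{n\geq1}w_na_n(p_n+p_n^*)+\sum_{n\geq1}w_na_n^2 .
\end{equation}
For $\xi\in\Lambda$, the vector $U_a\xi$ is a polynomial times $\ev(a)$. It lies in the domain of every power of $D$, which justifies the computations with unbounded operators below.

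\begin{lemma}\label{lem:bern}
Let $F$ be a real function on partitions that changes by at most $\gamma$ when a box is added. On the subspace of degree $d$, the operators $p_n$, $[F,p_n]$, and $[F,[F,p_n]]$ have norms at most $C\sqrt{d+n}$, $Cn\gamma\sqrt{d+n}$, and $Cn^2\gamma^2\sqrt{d+n}$, respectively. Here $C$ depends only on $q,t$.
\end{lemma}

\begin{proof}
The first bound is clear in the basis of monomials in the power sums. By the Pieri rule, $\langle\lambda|p_n|\mu\rangle=0$ unless $\lambda$ is obtained from $\mu$ by adding $n$ boxes. So for unit vectors $\psi,\psi'$ of degrees $d$ and $d+n$, the function $s\mapsto\langle\psi',e^{\im sF}p_ne^{-\im sF}\psi\rangle$ is a trigonometric sum with frequencies in $[-n\gamma,n\gamma]$. It is bounded on $\R$ by $C\sqrt{d+n}$. By Bernstein's inequality, each differentiation increases its supremum by a factor of at most $n\gamma$. Evaluate the first two derivatives at $s=0$.
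\end{proof}

\subsection{Locality of the operators}\label{ssec:loc}

We need the versions of $p_n$ with finitely many rows. Let $B\subset\Z_{>0}$ be a finite interval, and call a nonincreasing integer sequence $(\mu_i)_{i\in B}$ a \emph{signature}. The Macdonald Laurent polynomials $P_\mu$ in the variables $x_i$, $i\in B$, are orthogonal on the torus $|x_i|=1$ for the nonnegative weight $\prod_{i\ne j}(x_i/x_j;q)_\infty/(tx_i/x_j;q)_\infty$. Up to a constant, their squared norms are
\begin{equation}\label{eq:norm}
\prod_{i<j}\frac{(q^{\mu_i-\mu_j}t^{j-i};q)_\infty\,(q^{\mu_i-\mu_j+1}t^{j-i};q)_\infty}{(q^{\mu_i-\mu_j}t^{j-i+1};q)_\infty\,(q^{\mu_i-\mu_j+1}t^{j-i-1};q)_\infty}.
\end{equation}
For $B=\{1,\dots,N\}$ and $N\to\infty$, the ratios of these norms converge to the ratios of the norms in $\mathcal F$. See \cite[Section VI.9]{Mac} for both facts.

The Pieri rule \cite[Section VI.6]{Mac} expands the product of $P_\mu$ with the elementary symmetric function $e_k$. The sum runs over signatures $\lambda=\mu+\mathbf 1_I$ with $|I|=k$, and the coefficient of $P_\lambda$ is
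\begin{equation}\label{eq:pieri}
\prod_{i<j,\ i\notin I,\ j\in I}\kappa(\lambda_i-\lambda_j,\,j-i),\qquad \kappa(x,y)=\frac{(1-q^xt^{y+1})(1-q^{x+1}t^{y-1})}{(1-q^xt^y)(1-q^{x+1}t^y)} .
\end{equation}
Increasing $\mu_i-\mu_j$ from $x$ to $x+1$ multiplies the corresponding factor of \eqref{eq:norm} by $\kappa(x,j-i)$. In the orthonormal basis we therefore get
\begin{equation}\label{eq:amp}
\langle\lambda|e_k|\mu\rangle_B=\prod_{\substack{i<j\text{ in }B\\ |\{i,j\}\cap I|=1}}\kappa\big(\min(\lambda_i-\lambda_j,\mu_i-\mu_j),\,j-i\big)^{1/2}.
\end{equation}
Put $\zeta=\max(|t|,1/2)$. Then
\begin{equation}\label{eq:kappa}
\kappa(x,y)>0,\qquad|\log\kappa(x,y)|\le C\zeta^y,\qquad x\ge0,\ y\ge1 .
\end{equation}
So \eqref{eq:amp} holds in $\mathcal F$ as well, with $B=\Z_{>0}$ and partitions in place of signatures.

\begin{rem}
By the symmetry \cite[VI (6.6)]{Mac}, the coefficients \eqref{eq:pieri} are, up to normalization, those of the $k$th Macdonald operator at the points $x_i=q^{\mu_i}t^{N-i}$. In the same way, the matrix of $p_n$ is the operator $\mathcal D^N_{-n}$ of \cite[Section 4.2]{GZ} restricted to these points, up to a diagonal conjugation and an affine change.
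\end{rem}

For $\nu\in\Z_{\ge0}^B$ with $\sum_i\nu_i=n$, write $M^B(\mu,\nu)=\langle\mu+\nu|p_n|\mu\rangle_B$. We omit $B$ when $B=\Z_{>0}$.

\begin{lemma}\label{lem:loc}
Let $d$ be the diameter of $\supp\nu$. With $C$ depending only on $n,q,t$:
\begin{enumerate}
\item $|M^B(\mu,\nu)|\le C\zeta^{d/n}$, for finite $B$ and for $B=\Z_{>0}$.
\item If $\mu$ and $\mu+\nu$ are partitions, and $\supp\nu\subset B$ is at distance $b$ from $\Z\setminus B$, then $|M(\mu,\nu)-M^B(\mu|_B,\nu)|\le C\zeta^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the matrix of $\sum_{k\ge0}e_k$ restricted to the signatures $\mu+\beta$ with $0\le\beta\le\nu$. It is unipotent and has size at most $2^n$. Its entries are bounded by \eqref{eq:kappa}. Since $\log\sum_ke_k=\sum_n(-1)^{n-1}p_n/n$, the entry of $\log E$ from $\beta=0$ to $\beta=\nu$ equals $(-1)^{n-1}M^B(\mu,\nu)/n$. Note that $\log E$ is a fixed polynomial of degree $n$ in $E$. In particular, $M^B$ is bounded.

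For the second claim we may assume $b\ge2$. The admissible $\beta$ are then the same for $B$ and for $\Z_{>0}$. By \eqref{eq:amp} and \eqref{eq:kappa}, the two matrices $E$ differ by $O(\zeta^b)$, and so do their logarithms.

For the first claim we may assume $d\ge2n$. Split $\nu=\nu'+\nu''$ at the largest gap of its support, so that both parts are nonzero and their supports are at distance at least $d/n\geq2$. Let $E'$ and $E''$ be the matrices built from $(\mu,\nu')$ and $(\mu,\nu'')$. The set of admissible $\beta$ is the product of the corresponding sets for $\nu'$ and $\nu''$. The entries of $E$ and $E'\otimes E''$ differ only through factors of \eqref{eq:amp} with one index in each support. Hence $E=E'\otimes E''+O(\zeta^{d/n})$. Finally,
\[
\log(E'\otimes E'')=\log E'\otimes1+1\otimes\log E'',
\]
and this matrix has a zero entry from $0$ to $\nu$.
\end{proof}

\subsection{Positivity along rows and columns}\label{ssec:pos}

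Let $g$ be a real smooth function with compactly supported derivative. For $n\ge1$ we localize $p_n$ by the weight $g$:
\begin{equation}\label{eq:J}
J_n(g)=\frac Ln[X_g,p_n],\qquad J_{-n}(g)=J_n(g)^* .
\end{equation}
The entry of $J_n(g)$ from $\mu$ to $\mu+\nu$ is $M(\mu,\nu)$ times the average of $g(\text{content}/L)$ over the $n$ added boxes. In particular, $J_n(1)=p_n$. We also set
\[
J_0(g)=\sum_{\text{particles }x}g(x/L),\qquad\tilde J_0(g)=\sum_{\text{holes }x}g(x/L),\qquad\tilde J_n(g)=-w_nJ_n(g)\quad(n\ne0).
\]
The first sum requires $g$ to vanish near $-\infty$, and the second near $+\infty$. Fix $R>0$, and let $\Pi$ be the projection onto $|\lambda|\le RL^2$.

\begin{prop}\label{prop:pos}
Let $g\ge0$, and let $\vartheta(\phi)=\sum_n\vartheta_ne^{\im n\phi}$ be a nonnegative trigonometric polynomial. If $g$ vanishes near $-\infty$, then
\[
\Pi\Big(\sum_n\vartheta_nJ_n(g)\Big)\Pi\ge-C\sqrt L .
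\]
If $g$ vanishes near $+\infty$, the same holds with $\tilde J_n$ in place of $J_n$.
\end{prop}

\begin{proof}
Let $\ell=\lfloor\sqrt L\rfloor$, and consider the blocks $B=\{k+1,\dots,k+\ell\}$, $k\ge0$. Define an operator $p_n^B$ on $\mathcal F$ as follows: its entry from $\mu$ to $\mu+\nu$ is $M^B(\mu|_B,\nu)$ if $\supp\nu\subset B$, and all other entries vanish. Put $p^B_0=\ell$ and $p_{-n}^B=(p_n^B)^*$.

If the rows outside $B$ are fixed, then $\sum_n\vartheta_np_n^B$ is a compression of the operator of multiplication by $\sum_{i\in B}\vartheta(\arg x_i)$ on the torus. Hence it is nonnegative. It commutes with $v_B=(\lambda_{k+\ell+1}-k-\ell-1)/L$. Therefore
\begin{equation}\label{eq:blocks}
\sum_n\vartheta_nJ^\ell_n\ge0,\qquad\text{where}\quad J_n^\ell=\frac1\ell\sum_Bg(v_B)\,p_n^B .
\end{equation}
It remains to show that $\|(J_n(g)-J^\ell_n)\Pi\|\le C\sqrt L$ for each $n\ge0$. For $n=0$ the difference consists of the terms from the first $\ell$ particles.

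Let $n\ge1$, and compare the entries from $\mu$ to $\mu+\nu$, where $|\mu|\le RL^2$. Let $i$ be the smallest element of $\supp\nu$ and $d$ its diameter. At most $(d+1)^n$ vectors $\nu$ have given $i$ and $d$. Since $\mu_i\le RL^2/i$ and $g$ vanishes near $-\infty$, both entries are zero unless $i\le CL$.

Let $o_i(j)$ be the variation of $g$ between the points $(\mu_{i+j}-i-j)/L$ and $(\mu_i-i)/L$, so that $\sum_io_i(j)\le j\int|g'|$. Every value of $g$ that occurs in either entry is within $o_i(d+\ell)+C/L$ of $g((\mu_i-i)/L)$. If $i>\ell$, then exactly $\max(\ell-d,0)$ blocks contain $\supp\nu$. For each $b\ge1$, at most two of them have their complement at distance $b$ from $\supp\nu$. By Lemma \ref{lem:loc}, such a block satisfies $|M-M^B|\le C\min(\zeta^{d/n},\zeta^b)$. Altogether, the two entries differ by at most
\[
C\zeta^{d/n}\Big(\frac{d+1}{\ell}+\mathbf 1_{i\le\ell}+o_i(d+\ell)+\frac1L\Big)\mathbf 1_{i\le CL}.
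\]
The same bound holds with $o_i$ computed from $\mu+\nu$. Summing over $\nu$, with either $\mu$ or $\mu+\nu$ fixed, gives at most $C(L/\ell+\ell)$. The Schur test yields the required bound on the norm.

For the second claim we use the duality \cite[VI (5.1)]{Mac}. The automorphism $p_n\mapsto(-1)^{n-1}w_n^{-1}p_n$ is an isometry from the $(q,t)$ scalar product to the $(t,q)$ one, and it sends $|\lambda\rangle$ to $|\lambda'\rangle$. Transposition reverses contents and exchanges particles with holes. So the operator $J_n(g(-\,\cdot))$ for the parameters $(t,q)$ corresponds to $(-1)^n\tilde J_n(g)$, exactly for $n\ne0$ and up to $O(1)$ for $n=0$. Now apply the first claim to $\vartheta(\phi+\pi)$.
\end{proof}

\section{Law of Large Numbers}\label{sec:lln}

We work in the regime \eqref{eq:regime}. Section \ref{ssec:dens} shows that $J_n(g)/L$ is asymptotically a constant on all vectors resembling $\Omega_a$. Section \ref{ssec:shape} uses the case $n=0$; the other cases are needed for the fluctuations.

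\subsection{Limits of the localized operators}\label{ssec:dens}

By \eqref{eq:f} and Lemma \ref{lem:obs},
\begin{equation}\label{eq:A}
A:=\sum_{n\ge1}w_nc_n^2=\tfrac12(f,\W^{-1}f)=\int_\R\mathfrak h(v)\,dv .
\end{equation}

\begin{defn}
A bounded family of vectors $\psi=\psi_L$ in the domain of $D$ is \emph{almost coherent} if, as $L\to\infty$,
\[
(L^{-2}D-A)\psi\to0,\qquad(L^{-1}p_n^*-c_n)\psi\to0\quad\text{for each }n\ge1 .
\]
\end{defn}

Such families form a linear space. By \eqref{eq:H}, it contains $U_a\xi$ for every fixed $\xi\in\Lambda$.

\begin{prop}\label{prop:dens}
For almost coherent $\psi,\psi'$, real $g\in C_c^\infty(\R)$, and $n\in\Z$,
\[
L^{-1}\langle\psi',J_n(g)\psi\rangle-m_n(g)\langle\psi',\psi\rangle\to0 .
\]
Moreover, $\rho_v\ge0$ and $\W\rho_v\le1$ for almost every $v$.
\end{prop}

\begin{proof}
By polarization we may take $\psi'=\psi$. Choose $R=A+1$ in the definition of $\Pi$, so that $(1+L^{-2}D)(1-\Pi)\psi\to0$. By Lemma \ref{lem:bern}, replacing $\psi$ by $\Pi\psi$ does not affect the limits in question, and
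\begin{equation}\label{eq:crude}
\|J_n(g)\Pi\|\le C_nL\|g\|_\infty,\qquad n\ne0 .
\end{equation}
For compactly supported $g$ we also have $\|J_0(g)\|\leq CL$. It suffices to argue along subsequences. If $\|\psi\|\to0$, there is nothing to prove. Otherwise we normalize, and thus assume
\[
\psi=\Pi\psi,\qquad\|\psi\|=1,\qquad L^{-2}\langle\psi,D\psi\rangle\to A,\qquad L^{-1}\langle\psi,p_n\psi\rangle\to c_n .
\]

\emph{Step 1: local densities.} By a diagonal argument, we may assume that the limits
\[
j_n(g)=\lim L^{-1}\langle\psi,J_n(g)\psi\rangle,\qquad \tilde\jmath_n(g)=\lim L^{-1}\langle\psi,\tilde J_n(g)\psi\rangle
\]
exist for all $n$ and all $g\in C_c^\infty(\R)$. Particles and holes together fill $\Z$, so $j_0(g)+\tilde\jmath_0(g)=\int g$. For $g\ge0$, both sequences are positive definite by Proposition \ref{prop:pos}. In particular $|j_n(g)|\le j_0(g)\le\int g$, so $j_n$ and $\tilde\jmath_n$ are given by bounded densities $j_n(v)$ and $\tilde\jmath_n(v)$.

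For almost every $v$, these densities again form positive definite sequences in $n$. By Herglotz's theorem there are nonnegative measures $\sigma_v,\tilde\sigma_v$ on $\mathbb T$ with
\[
j_n(v)=(e^{\im n\phi},\sigma_v),\qquad\tilde\jmath_n(v)=(e^{\im n\phi},\tilde\sigma_v).
\]
The relations $j_0+\tilde\jmath_0=1$ and $w_nj_n+\tilde\jmath_n=0$, $n\neq0$, say that
\begin{equation}\label{eq:ph}
\W\sigma_v+\tilde\sigma_v=1 .
\end{equation}
Thus $\sigma_v+\tilde\sigma_v=1-K*\sigma_v$, and both measures have bounded densities, which we denote by the same letters.

\emph{Step 2: global constraints.} The size $|\lambda|$ is the sum of $|x+\frac12|$ over the particles $x\ge0$ and the holes $x<0$. Hence
\begin{equation}\label{eq:area}
\int_\R v\big(j_0(v)-\mathbf 1_{v<0}\big)dv=\int_0^\infty v\,j_0(v)\,dv+\int_{-\infty}^0|v|\,\tilde\jmath_0(v)\,dv\le A .
\end{equation}
For $n\ne0$ we have $|j_n(v)|\le C\min(j_0(v),\tilde\jmath_0(v))$, and the right-hand side is integrable by \eqref{eq:area}.

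Write $1=g_-+g_0+g_+$ with smooth nonnegative terms, where $g_0$ has compact support and $g_\pm$ are supported in $\{\pm v\ge V\}$. On the range of $\Pi$, both $J_0(g_+)$ and $\tilde J_0(g_-)$ are at most $CL/V$. By Proposition \ref{prop:pos}, $\limsup L^{-1}|\langle\psi,J_n(g_\pm)\psi\rangle|\le C/V$ for $n\ne0$. Since $J_n(1)=p_n$ for $n\ge1$, letting $V\to\infty$ gives $\int j_n(v)\,dv=c_{|n|}$. Summing against the Fourier coefficients of $f$, we obtain
\begin{equation}\label{eq:energy}
\int_\R(f,\sigma_v)\,dv=2A .
\end{equation}

\emph{Step 3: identification.} From $f-v=\W\eps_v-\eta_v$ and \eqref{eq:ph} we get
\[
(\eps_v,\tilde\sigma_v)+(\eta_v,\sigma_v)=(1,\eps_v)-(f-v,\sigma_v)=\mathfrak h(v)+v\big(j_0(v)-\mathbf 1_{v<0}\big)-(f,\sigma_v).
\]
By \eqref{eq:A}, \eqref{eq:area}, and \eqref{eq:energy}, the integral of the right-hand side is at most $A+A-2A=0$. Both terms on the left are nonnegative, so they vanish for almost every $v$. That is, $\W\sigma_v=1$ on $\{\eps_v>0\}$ and $\sigma_v=0$ on $\{\eta_v>0\}$.

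By Lemma \ref{lem:obs}, these two sets cover the circle and $\rho_v$ satisfies the same equations. Hence $(\sigma_v-\rho_v,\W(\sigma_v-\rho_v))=0$, and $\sigma_v=\rho_v$. This proves that $j_n(g)=m_n(g)$. Taking $\psi=\Omega_a$ and using $\sigma_v,\tilde\sigma_v\ge0$, we also get the two inequalities for $\rho_v$.
\end{proof}

\subsection{Convergence of height functions: proofs of Theorems \ref{thm:lln} and \ref{thm:lln2}}\label{ssec:shape}

\begin{proof}[Proof of Theorem \ref{thm:lln}]
Take a real $g\in C_c^\infty(\R)$ and put $F=J_0(g)/L$. This function of $\lambda$ is bounded, and it changes by $O(L^{-2})$ when a box is added. By Lemma \ref{lem:bern}, $F\Omega_a$ is almost coherent. Proposition \ref{prop:dens} with $\psi=\Omega_a$ and $\psi'\in\{\Omega_a,F\Omega_a\}$ gives $\E F\to m_0(g)$ and $\E F^2\to m_0(g)^2$.

Thus the rescaled counting measure of the particles converges vaguely, in probability, to $\hat\rho_v(0)\,dv=-\partial_v(1,\eps_v)\,dv$. For $|x|\ge VL$ we have $h_\lambda(x)\le|\lambda|/(VL)$, and $\E|\lambda|=O(L^2)$. Together with \eqref{eq:height}, this gives convergence at each $v$. The same tail bound and the Lipschitz property make the convergence uniform.
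\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lln2}]
For $\tau\ne0$, pointwise convergence follows from Theorem \ref{thm:lln} and \eqref{eq:slice}. The map $\tau\mapsto f_\tau$ is continuous from $\R$ to $L^2(\mathbb T)$, so $\mathfrak h_\tau(v)$ is continuous on $\R^2$. Since $h_{\lambda^k}(x)$ is $1$--Lipschitz in $k$ and $x$, convergence on a dense set implies uniform convergence on compact sets.
\end{proof}

\section{Central Limit Theorem}\label{sec:clt}

We show that, after conjugation by $U_a$, a centered linear statistic converges to a linear combination of the operators $p_n$ and $p_n^*$. We then compute the transition operator between adjacent slices in the same coordinates.

\subsection{Convergence of operators: proof of Theorem \ref{thm:clt}}

For real $g\in C_c^\infty(\R)$ set
\[
Y_L=U_a^{-1}(X_g-\E X_g)U_a,\qquad\Phi=\sum_{n\ge1}w_nm_n(g)\,(p_n+p_n^*).
\]
The operator $Y_L$ is self-adjoint, and its domain contains $\Lambda$. At first we regard $\Phi$ only as a form on $\Lambda$.

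\begin{prop}\label{prop:strong}
In the regime \eqref{eq:regime}, $\sum_nnw_nm_n(g)^2<\infty$, the operator $\Phi$ is essentially self-adjoint on $\Lambda$, and $e^{\im Y_L}\to e^{\im\Phi}$ strongly.
\end{prop}

\begin{proof}
\emph{Step 1: matrix elements.} By \eqref{eq:J}, $[p_n^*,X_g]=\frac nLJ_{-n}(g)$. For $\xi,\xi'\in\Lambda$, Proposition \ref{prop:dens} gives
\[
\langle p_n\xi',Y_L\xi\rangle-\langle\xi',Y_Lp_n^*\xi\rangle=\frac nL\langle U_a\xi',J_{-n}(g)U_a\xi\rangle\to n\,m_n(g)\langle\xi',\xi\rangle .
\]
The form $\Phi$ satisfies the limiting relation exactly. Both forms are symmetric, and $\langle1,Y_L1\rangle=\langle1,\Phi1\rangle=0$. Induction on the total degree of two monomials now shows that
\begin{equation}\label{eq:weak}
\langle\xi',Y_L\xi\rangle\to\langle\xi',\Phi\xi\rangle,\qquad\xi,\xi'\in\Lambda .
\end{equation}

\emph{Step 2: compactness.} Let $\xi\in\Lambda$ be homogeneous of degree $k$, and put $\psi=U_a\xi$ and $H=U_aDU_a^{-1}$. Then $H\psi=k\psi$. Since $X_g$ commutes with $D$, formula \eqref{eq:H} gives
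\[
\langle Y_L\xi,(D-k)Y_L\xi\rangle=\tfrac12\langle\psi,[X_g,[H,X_g]]\psi\rangle=\sum_{n\geq 1}w_na_n\operatorname{Re}\langle\psi,[X_g,[X_g,p_n]]\psi\rangle .
\]
Adding a box changes $X_g$ by at most $\|g\|_\infty/L$, and $\langle\psi,D\psi\rangle=O(L^2)$. By Lemma \ref{lem:bern} and \eqref{eq:regime}, the right-hand side is at most
\[
C\sum_{n\geq1}Le^{-n/C}\cdot\frac{n^2}{L^2}\cdot(L+\sqrt n)\le C .
\]
The components of $Y_L\xi$ of degree at most $k$ are bounded by \eqref{eq:weak}. It follows that $\langle Y_L\xi,(D+1)Y_L\xi\rangle$ is bounded. The eigenspaces of $D$ are finite-dimensional, so the vectors $Y_L\xi$ lie in a compact set. Together with \eqref{eq:weak}, this gives $Y_L\xi\to\Phi\xi$ in norm. For $\xi=1$ we find
\[
\|\Phi1\|^2=\sum_{n\geq1}nw_nm_n(g)^2<\infty .
\]

\emph{Step 3: exponentials.} The last bound means that $\Phi$ is a Segal field operator. It is essentially self-adjoint on the finite particle vectors, and bounded on each subspace with a fixed number of particles \cite[Section X.7]{RS}. Since $\Lambda$ meets each such subspace in a dense set, $\Lambda$ is a core. For $\xi\in\Lambda$,
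\[
\big((Y_L-\im)^{-1}-(\Phi-\im)^{-1}\big)(\Phi-\im)\xi=(Y_L-\im)^{-1}(\Phi-Y_L)\xi\to0 .
\]
Hence $Y_L\to\Phi$ in the strong resolvent sense, which implies the convergence of the exponentials \cite[Theorem VIII.21]{RS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
We have
\[
\E e^{\im(X_g-\E X_g)}=\langle1,e^{\im Y_L}1\rangle\to\langle1,e^{\im\Phi}1\rangle=e^{-\|\Phi1\|^2/2}.
\]
Apply this to all real multiples of $g$.
\end{proof}

\subsection{Adjacent slices: proof of Theorem \ref{thm:clt2}}

All numbers $P_\lambda[a^k]$ are positive, because $a^k$ consists of the power sums of infinitely many positive variables. Therefore
\[
\mathcal U_k:L^2(\mathbb M_{a^k})\to\mathcal F,\qquad F\mapsto U_{a^k}^{-1}F\,\Omega_{a^k},
\]
is unitary. It sends the constant function $1$ to $1\in\Lambda$.

\begin{lemma}\label{lem:ou}
Let $|k-k'|=1$, and let $T$ be the operator $F\mapsto\E[F(\lambda^{k'})\mid\lambda^k=\cdot\,]$. Then $\mathcal U_kT\,\mathcal U_{k'}^{-1}=r^{D/2}$.
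\end{lemma}

\begin{proof}
Exchanging $k$ and $k'$ replaces $T$ by its adjoint, and the chain is invariant under $k\mapsto-k$. So we may assume that $k\ge0$ and $k'=k+1$.

For a sequence $\delta$, write $\delta^{(j)}_n=r^{nj/2}\delta_n$. The function $\mathcal U_k^{-1}\ev(\delta)$ has mean $\langle1,\ev(\delta)\rangle=1$, and it is proportional to
\[
\frac{P_\lambda[a^k+\delta]}{P_\lambda[a^k]}=\frac{P_\lambda[z^k+\delta^{(k)}]}{P_\lambda[z^k]} .
\]
By \eqref{eq:trans} and the branching rule, $T\,\mathcal U_{k+1}^{-1}\ev(\delta)$ is proportional to $P_\lambda[z^k+\delta^{(k+1)}]/P_\lambda[z^k]$. It also has mean $1$, so it equals $\mathcal U_k^{-1}\ev(\delta^{(1)})$. It remains to note that $\ev(\delta^{(1)})=r^{D/2}\ev(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt2}]
Assume that $\tau_1\le\dots\le\tau_d$ and put $k_i=\lfloor\tau_iL\rfloor$. Let $Y_{L,i}$ and $\Phi_i$ be the operators built from $a^{k_i}$ and $g_i$. By the Markov property and Lemma \ref{lem:ou}, the characteristic function of \eqref{eq:vec} at $(1,\dots,1)$ equals
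\[
\big\langle1,\ e^{\im Y_{L,1}}\,r^{(k_2-k_1)D/2}\,e^{\im Y_{L,2}}\cdots r^{(k_d-k_{d-1})D/2}\,e^{\im Y_{L,d}}\,1\big\rangle .
\]
All factors are contractions and converge strongly, by Proposition \ref{prop:strong}. The limit is
\[
\big\langle1,\ e^{\im\Phi_1}e^{-(\tau_2-\tau_1)D/2}e^{\im\Phi_2}\cdots e^{\im\Phi_d}1\big\rangle=\exp\Big(-\frac12\sum_{i,j}\big\langle\Phi_i1,e^{-|\tau_i-\tau_j|D/2}\Phi_j1\big\rangle\Big).
\]
To see the equality, apply the factors one at a time to vectors $\ev(\delta)$ with complex $\delta$. The operator $e^{-sD}$ multiplies $\delta_n$ by $e^{-ns}$, and $e^{\im\Phi}\ev(\delta)=e^{-x\cdot x/2+\im x\cdot\delta}\,\ev(\delta+\im x)$ with $x_n=nm_n(g)$. The scalar products in the exponent are the entries \eqref{eq:cov}. Multiplying the $g_i$ by arbitrary reals finishes the proof.
\end{proof}

\section{Identifying the limit field}\label{sec:gff}

Let $u_n(\alpha)=(\cos n\phi,\rho^\alpha)$. By Proposition \ref{prop:krein}, the functions $\chi_n=n\sqrt{2\pi w_n}\,u_n$ form an orthonormal basis of $L^2((0,\pi),Z^{-2}d\alpha)$. They are the Dirichlet eigenfunctions of $-Z^2\partial_\alpha Z^{-2}\partial_\alpha$, with eigenvalues $n^2$. Separation of variables gives
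\begin{equation}\label{eq:green}
\frac1\pi G\big((s,\alpha),(s',\alpha')\big)=\sum_{n\geq1}\frac{\chi_n(\alpha)\chi_n(\alpha')}{2\pi n}e^{-n|s-s'|}=\sum_{n\geq1}nw_nu_n(\alpha)u_n(\alpha')e^{-n|s-s'|}.
\end{equation}
In view of \eqref{eq:cov}, we need to show that each $\rho_{\tau,v}$ is one of the functions $\rho^\alpha$.

\subsection{Positivity on arcs}

\begin{lemma}\label{lem:arc}
For every $\alpha\in[0,\pi]$ we have $\rho^\alpha\ge0$ and $\W\rho^\alpha\le1$.
\end{lemma}

\begin{proof}
The cases $\rho^0=0$ and $\rho^\pi=1$ are clear. For $0<\alpha<\pi$ put $F=\cos\phi-\cos\alpha$. Define a function $f$ with mean zero and a number $v_0$ by $f-v_0=F+K*\max(F,0)$. Then $\eps_{v_0}=\max(F,0)$ by \eqref{eq:kkt}. The function $f$ is even and real-analytic, so it has the form \eqref{eq:f}, and $a_n=Lc_n$ satisfies \eqref{eq:regime}. By Proposition \ref{prop:dens} and Lemma \ref{lem:obs}, for almost every $v$,
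\[
\rho_v\ge0,\qquad\W\rho_v\le1,\qquad\rho_v=\mathbf 1_{\{\eps_v>0\}}(1-K*\rho_v).
\]
As $v\to v_0$, the functions $\eps_v-\eta_v=f-v-K*\eps_v$ converge uniformly to $F$. Hence $\mathbf 1_{\{\eps_v>0\}}\to\mathbf 1_{[-\alpha,\alpha]}$ almost everywhere. The functions $\rho_v$ are bounded in $L^2$. Any weak limit point $\rho$ satisfies $\rho=\mathbf 1_{[-\alpha,\alpha]}(1-K*\rho)$, so it equals $\rho^\alpha$. Both inequalities pass to the weak limit.
\end{proof}

\subsection{Coordinates on the liquid region: proof of Theorem \ref{thm:gff}}

\begin{proof}[Proof of Theorem \ref{thm:gff}]
Consider the smooth function
\[
S(\alpha)=\sum_{n\geq1}n^2w_nc_nu_n(\alpha).
\]
We claim that $S>0$ on $(0,\pi)$. In the Plancherel case, $S$ is a positive multiple of the lowest eigenfunction $u_1$, and $u_1'(0)=1/\pi>0$. For plane partitions, $c_n=e^{-ns}/n$ with $s=|\tau|/2>0$. Since $u_n'(0)=1/\pi$, formula \eqref{eq:green} gives
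\[
S(\alpha)=\partial_{\alpha'}G\big((s,\alpha),(0,\alpha')\big)\big|_{\alpha'=0},
\]
which is positive by Hopf's boundary lemma.

Choose a function $V$ on $[0,\pi]$ with $V'=-2\pi Z^{-2}S$. It is strictly decreasing. Let $\alpha(v)$ be its inverse, extended by $0$ for $v\ge V(0)$ and by $\pi$ for $v\le V(\pi)$. Define
\[
\bar\eps_v=\int_v^\infty\rho^{\alpha(v')}dv',\qquad\bar\eta_v=\int_{-\infty}^v\big(1-\W\rho^{\alpha(v')}\big)dv' .
\]
Both functions are nonnegative by Lemma \ref{lem:arc}. The first vanishes outside the arc $[-\alpha(v),\alpha(v)]$, and the second vanishes inside it.

The even function $\bar f=\W\bar\eps_v-\bar\eta_v+v$ has zero derivative in $v$. Evaluating at $v=V(\pi)$ and using the orthogonality of the $u_n$, we find for $n\ge1$
\[
(\cos n\phi,\bar f)=w_n\int_0^\pi u_n(\alpha)\,2\pi Z(\alpha)^{-2}S(\alpha)\,d\alpha=w_nc_n .
\]
So $\bar f-f$ is a constant. Adding a constant to $V$ adds the same constant to $\bar f$, and we choose it so that $\bar f=f$. Then \eqref{eq:kkt} shows that $\eps_v=\bar\eps_v$ and $\eta_v=\bar\eta_v$. In particular,
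\[
\rho_v=\rho^{\alpha(v)},\qquad\hat\rho_v(n)=u_n(\alpha(v)).
\]

The function $1-K*\rho^\alpha(\phi)$ is close to $Z(\alpha)>0$ when $|\phi|$ is close to $\alpha$. It equals $\rho^\alpha$ inside the arc and $1-\W\rho^\alpha$ outside. Hence $\eps_v>0$ for $|\phi|<\alpha(v)$, and $\eta_v>0$ for $\alpha(v)<|\phi|\le\pi$. It follows that $V(0)=v_+$ and $V(\pi)=v_-$. Finally, $u_n(0)=u_n(\pi)=0$, so
\[
m_n(g)=\int_{v_-}^{v_+}g(v)\,u_n(\alpha(v))\,dv .
\]
Substituting this into Theorems \ref{thm:clt} and \ref{thm:clt2} and comparing with \eqref{eq:green} completes the proof.
\end{proof}

\appendix
\section{Identities for integral equations on an arc}

The following statement is an instance of Krein's theory \cite{Kr}. We include a proof in our notation.

\begin{prop}\label{prop:krein}
The function $Z$ is smooth and positive on $[0,\pi]$. For $n,m\ge1$, the functions $u_n(\alpha)=(\cos n\phi,\rho^\alpha)$ satisfy
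\[
-(Z^{-2}u_n')'=n^2Z^{-2}u_n,\qquad u_n(0)=u_n(\pi)=0,\qquad u_n'(0)=\frac1\pi,\qquad\int_0^\pi\frac{u_nu_m}{Z^2}\,d\alpha=\frac{\mathbf 1_{n=m}}{2\pi n^2w_n}.
\]
They are complete in $L^2(0,\pi)$. The function $Z$ is constant if and only if $q=t$.
\end{prop}

\begin{proof}
For a smooth function $F$ on $\mathbb T$, let $F_\alpha$ be the solution of
\begin{equation}\label{eq:dress}
F_\alpha(\phi)+\int_{-\alpha}^\alpha K(\phi-\phi')F_\alpha(\phi')\frac{d\phi'}{2\pi}=F(\phi),\qquad\phi\in\mathbb T .
\end{equation}
It exists and is unique because $\W$ is positive definite. Rescaling the arc to $[-1,1]$ shows that it is smooth in $(\alpha,\phi)$. For $F=1$, its restriction to the arc is $\rho^\alpha$ and its value at $\pm\alpha$ is $Z(\alpha)$.

Let $R_\alpha$ be the solution of \eqref{eq:dress} with right-hand side $K(\phi-\alpha)/2\pi$. The operator in \eqref{eq:dress} is symmetric on the arc and commutes with $\phi\mapsto-\phi$. Therefore
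\begin{equation}\label{eq:volt}
F_\alpha(\pm\alpha)=F(\pm\alpha)-\int_{-\alpha}^\alpha F(\phi)R_\alpha(\pm\phi)\,d\phi .
\end{equation}
Differentiate \eqref{eq:dress} in $\alpha$, and also in $\phi$ with an integration by parts. This gives
\begin{align*}
\partial_\alpha F_\alpha(\phi)&=-F_\alpha(\alpha)R_\alpha(\phi)-F_\alpha(-\alpha)R_\alpha(-\phi),\\
\partial_\phi F_\alpha(\phi)&=(F')_\alpha(\phi)+F_\alpha(\alpha)R_\alpha(\phi)-F_\alpha(-\alpha)R_\alpha(-\phi).
\end{align*}
Put $\gamma(\alpha)=-2R_\alpha(-\alpha)$. Adding the two formulas at $\phi=\alpha$, we get
\begin{equation}\label{eq:k1}
\frac{d}{d\alpha}F_\alpha(\alpha)=(F')_\alpha(\alpha)+\gamma(\alpha)F_\alpha(-\alpha).
\end{equation}
For another smooth function $\tilde F$, the first formula and \eqref{eq:volt} give
\begin{equation}\label{eq:k2}
\frac{d}{d\alpha}\int_{-\alpha}^\alpha\tilde FF_\alpha\,d\phi=\tilde F_\alpha(\alpha)F_\alpha(\alpha)+\tilde F_\alpha(-\alpha)F_\alpha(-\alpha).
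\end{equation}

Let $\mathsf c_n(\alpha)$ and $\mathsf s_n(\alpha)$ be the values $F_\alpha(\alpha)$ for $F=\cos n\phi$ and $F=\sin n\phi$. By \eqref{eq:k1},
\[
Z'=\gamma Z,\qquad\mathsf c_n'=-n\mathsf s_n+\gamma\mathsf c_n,\qquad\mathsf s_n'=n\mathsf c_n-\gamma\mathsf s_n,
\]
with $Z(0)=\mathsf c_n(0)=1$ and $\mathsf s_n(0)=0$. Hence $Z>0$, $(Z\mathsf s_n)'=nZ\mathsf c_n$, and $(\mathsf c_n/Z)'=-n\mathsf s_n/Z$. By \eqref{eq:k2}, $u_n'=Z\mathsf c_n/\pi$, and so $u_n=Z\mathsf s_n/(\pi n)$. The differential equation and the values at $0$ follow. Also $u_n(\pi)=0$, since $\rho^\pi=1$.

Integrating \eqref{eq:k2} for two sines, we obtain
\[
\int_0^\pi\mathsf s_n\mathsf s_m\,d\alpha=\pi(\sin m\phi,\W^{-1}\sin n\phi)=\frac{\pi\mathbf 1_{n=m}}{2w_n},
\]
which is the orthogonality relation. By \eqref{eq:volt}, the map sending an odd function $F$ to $\alpha\mapsto F_\alpha(\alpha)$ is the identity plus a Volterra operator with a bounded kernel. It is therefore invertible on $L^2(0,\pi)$. Thus the $\mathsf s_n$ are complete, and so are the $u_n$.

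If $q=t$, then $K=0$ and $Z=1$. Conversely, if $Z$ is constant, then $Z=1$ and $u_1(\alpha)=\pi^{-1}\sin\alpha$. The orthogonality relation then forces $w_1=1$, that is, $q=t$.
\end{proof}

\begin{thebibliography}{DKLM}

\bibitem[Ah]{Ahn} A. Ahn, Global universality of Macdonald plane partitions, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem[BBW]{BBW} D. Betea, J. Bouttier, H. Walsh, Multicritical Schur measures and higher-order analogues of the Tracy--Widom distribution, \emph{Math. Phys. Anal. Geom.} 27 (2024).

\bibitem[BIK]{BIK} N. M. Bogoliubov, A. G. Izergin, N. A. Kitanine, Correlation functions for a strongly correlated boson system, \emph{Nuclear Phys. B} 516 (1998).

\bibitem[BC]{BC} A. Borodin, I. Corwin, Macdonald processes, \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem[BD]{BD} Y. Brun, J. Dubail, The inhomogeneous Gaussian free field, with application to ground state correlations of trapped 1d Bose gases, \emph{SciPost Phys.} 4 (2018).

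\bibitem[CK]{CK} R. Cerf, R. Kenyon, The low-temperature expansion of the Wulff crystal in the 3D Ising model, \emph{Comm. Math. Phys.} 222 (2001).

\bibitem[Di]{Dim} E. Dimitrov, KPZ and Airy limits of Hall--Littlewood random plane partitions, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem[DF]{DF} M. Do{\l}\k{e}ga, V. F\'eray, Gaussian fluctuations of Young diagrams and structure constants of Jack characters, \emph{Duke Math. J.} 165 (2016).

\bibitem[DKLM]{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, preprint (2026).

\bibitem[Fe]{Fe} R. P. Feynman, Atomic theory of the two-fluid model of liquid helium, \emph{Phys. Rev.} 94 (1954).

\bibitem[GKW]{dGKW} J. de Gier, R. Kenyon, S. Watson, Limit shapes for the asymmetric five vertex model, \emph{Comm. Math. Phys.} 385 (2021).

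\bibitem[GMT]{GMT} A. Giuliani, V. Mastropietro, F. Toninelli, Height fluctuations in interacting dimers, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem[GH]{GH} V. Gorin, J. Huang, Dynamical loop equation, \emph{Ann. Probab.} 52 (2024).

\bibitem[GZ]{GZ} V. Gorin, L. Zhang, Interlacing adjacent levels of $\beta$--Jacobi corners processes, \emph{Probab. Theory Related Fields} 172 (2018), arXiv:1612.02321.

\bibitem[GBDJ]{GBDJ} E. Granet, L. Budzik, J. Dubail, J. L. Jacobsen, Inhomogeneous Gaussian free field inside the interacting arctic curve, \emph{J. Stat. Mech.} (2019).

\bibitem[HXX]{HXX} J. Huang, S. Xu, Y. Xu, Dynamical edge universality and the Airy$_\beta$ line ensemble, arXiv:2611.25364.

\bibitem[IO]{IO} V. Ivanov, G. Olshanski, Kerov's central limit theorem for the Plancherel measure on Young diagrams, in \emph{Symmetric Functions 2001}, Kluwer, 2002.

\bibitem[Kr]{Kr} M. G. Krein, Continuous analogues of propositions on polynomials orthogonal on the unit circle, \emph{Dokl. Akad. Nauk SSSR} 105 (1955).

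\bibitem[LL]{LL} E. H. Lieb, W. Liniger, Exact analysis of an interacting Bose gas I; E. H. Lieb, part II, \emph{Phys. Rev.} 130 (1963).

\bibitem[LS]{LS} B. F. Logan, L. A. Shepp, A variational problem for random Young tableaux, \emph{Adv. Math.} 26 (1977).

\bibitem[Ma]{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mo]{Moll} A. Moll, Gaussian asymptotics of Jack measures on partitions from weighted enumeration of ribbon paths, \emph{Int. Math. Res. Not.} (2023).

\bibitem[Ne]{Negut} A. Negut, Operators on symmetric polynomials, arXiv:1310.3515.

\bibitem[OR]{OR} A. Okounkov, N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics}, vols. I and II, Academic Press, 1972 and 1975.

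\bibitem[Ts]{Ts} N. V. Tsilevich, Quantum inverse scattering method for the $q$-boson model and symmetric functions, \emph{Funct. Anal. Appl.} 40 (2006).

\bibitem[VK]{VK} A. M. Vershik, S. V. Kerov, Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux, \emph{Soviet Math. Dokl.} 18 (1977).

\bibitem[Vu1]{V1} M. Vuleti\'c, The shifted Schur process and asymptotics of large random strict plane partitions, \emph{Int. Math. Res. Not.} (2007).

\bibitem[Vu2]{V2} M. Vuleti\'c, A generalization of MacMahon's formula, \emph{Trans. Amer. Math. Soc.} 361 (2009).

\end{thebibliography}

\end{document}
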